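\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\ho}{\hat\omega}
\newcommand{\W}{\wedge}
\newcommand{\db}{\bar\partial}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}

\title[Asymptotically conical Bismut Hermitian-Einstein metrics]{Asymptotically conical pluriclosed metrics with vanishing Bismut Ricci form}
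\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Calabi--Yau theorem with torsion. On a Stein asymptotically conical Calabi--Yau manifold of dimension $n\geq3$, every Aeppli class, defined by means of decaying forms, contains exactly one asymptotically conical pluriclosed metric with vanishing Bismut Ricci form. No symmetry and no smallness are assumed. Without the Stein hypothesis, the same holds for every class containing a metric that is K\"ahler near the exceptional set. On Stein threefolds with non-flat cone, the solutions are parametrized by the decaying harmonic $2$-forms and have non-negative scalar curvature and full Bismut holonomy $\SU(3)$. This gives complete non-K\"ahler examples with arbitrary flux on infinitely many affine threefolds. On the affine quadric, it shows that every asymptotically conical solution is $\SO(4)$-invariant.
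\end{abstract}

\maketitle

\section{Introduction}
A Hermitian metric $\om$ is \emph{Bismut Hermitian-Einstein} (BHE) if $dd^c\om=0$ and its Bismut Ricci form $\rho^B$ vanishes. These equations generalize the K\"ahler Ricci-flat condition \cite{GJS,GS}. On a compact manifold with a holomorphic volume form they have only K\"ahler solutions, but on non-compact manifolds this rigidity fails.

Podest\`a and Raffero \cite{PR} proved that the $\SO(4)$-invariant BHE metrics on the affine quadric $Q_3=\{z\in\C^4:\sum z_j^2=1\}$ form, up to scale, a family $g_c$, $|c|\leq1$, of complete metrics with Bismut holonomy $\SU(3)$. The metric $g_0$ is Stenzel's, and the others are not K\"ahler. The family had been predicted in the physics literature, see \cite{MM}. It was obtained independently by Foscolo and Garcia-Fern\'andez \cite{FG}, who showed that $g_c$ is asymptotically conical for $|c|<1$ and also found full holonomy examples in dimension two. The complete examples of \cite{PR2,BCFM} have reduced holonomy. The threefolds in all these constructions have cohomogeneity one. Here we solve the equations without symmetry, on a large class of manifolds of any dimension $n\ge3$.

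Let $(X,J,g_0,\om_0)$ be an \emph{asymptotically conical} (AC) \emph{Calabi--Yau manifold}; from now on $g_0$ denotes its metric. Thus $X$ is connected and Ricci-flat K\"ahler, with a parallel holomorphic volume form $\Omega$. The complement of a compact set is identified with the end of a Ricci-flat K\"ahler cone $(\cC,J_\cC,g_\cC)$ with compact connected link $\Sigma$, and $g_0-g_\cC$, $J-J_\cC$ belong to $C^\infty_{<0}$. Here $r\geq1$ extends the radius of the cone, $C^\infty_\lambda$ consists of the tensors whose $k$-th derivatives are $O(r^{\lambda-k})$ for all $k$, and $C^\infty_{<\lambda}=\bigcup_{\lambda'<\lambda}C^\infty_{\lambda'}$. These manifolds are classified in \cite{CH2}. The \emph{exceptional set} $E\subset X$ is the union of the compact irreducible analytic subsets of positive dimension. It is compact, and it is empty exactly when $X$ is Stein.

We call a Hermitian metric $\om$ on $(X,J)$ AC if $\om-\om_0\in C^\infty_{<0}$, and we let $\cM$ be the set of AC BHE metrics. For a real $1$-form $a$ we put $Da=(da)^{1,1}$. The \emph{class} of an AC pluriclosed metric $\om$ is the class of $\om-\om_0$ in the weighted Aeppli space
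\[
\cA=\frac{\{\gamma\in C^\infty_{<0}\ \text{real of type }(1,1):\ dd^c\gamma=0\}}{\{Da:\ a\in C^\infty_{<1}\}}.
\]
Its \emph{flux} is $[-d^c\om]|_\Sigma\in H^3(\Sigma,\R)$, which depends only on the class. A number $\delta\in(-2,0)$ is \emph{admissible} if $\cC$ has no non-zero harmonic function homogeneous of degree $\delta+2$. This excludes finitely many values, all in $[-1,0)$.

\begin{theorem}\label{main}
Let $X$ be an AC Calabi--Yau manifold of complex dimension $n\geq3$.
\begin{enumerate}[i)]
\item Let $\ho$ be an AC pluriclosed metric which is K\"ahler on a neighbourhood of $E$. Then its class contains exactly one AC BHE metric $\om$. If $\ho-\om_0\in C^\infty_\delta$ with $\delta$ admissible, then $\om-\om_0\in C^\infty_\delta$.
\item If $X$ is Stein, the map $\cM\to\cA$, $\om\mapsto[\om-\om_0]$, is a bijection.
\item If the holonomy algebra of $\cC$ is $\mathfrak{su}(n)$, every $\om\in\cM$ has Bismut holonomy $\SU(n)$.
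\end{enumerate}
\end{theorem}

This is the analogue with torsion of the AC Calabi--Yau theorem, for which see \cite{CH1}. In dimension three the space $\cA$ can be computed.

\begin{theorem}\label{three}
Let $X$ be a Stein AC Calabi--Yau threefold whose cone is not flat.
\begin{enumerate}[i)]
\item $\cM$ is in bijection with the space $\cH$ of $g_0$-harmonic $2$-forms in $C^\infty_{<0}$, and $b_2(\Sigma)\leq\dim\cH<\infty$.
\item If $b_2(X)=0$, every $\kappa\in H^3(\Sigma,\R)$ is the flux of exactly one $\om\in\cM$ such that $\om-\om_0\in C^\infty_\delta$ for all $\delta>-2$. This metric is K\"ahler only for $\kappa=0$. If the Sasaki structure of $\Sigma$ is regular, $\cM$ has no other elements.
\item Every $\om\in\cM$ has Bismut holonomy $\SU(3)$ and non-negative scalar curvature, which vanishes exactly where $d\om$ does.
\item On $Q_3$ with the Stenzel metric, every $\om\in\cM$ is $\SO(4)$-invariant. It is therefore homothetic to one of the metrics $g_c$, $|c|<1$, of \cite{PR}.
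\end{enumerate}
\end{theorem}

For example, the affine cubic $\{\sum_{j=1}^4z_j^3=1\}$ has $\cM\cong\R^6$. For every $p\geq2$, the hypersurface $\{xy=z^p+w^p+1\}\subset\C^4$ carries a $(p-1)$-parameter family of complete non-K\"ahler BHE metrics with full Bismut holonomy; the case $p=2$ is the quadric. To our knowledge these are the first such threefolds other than $Q_3$.

\smallskip
We prove Theorem \ref{main} by the continuity method. Openness follows from a Weitzenb\"ock formula, which identifies the gauge-fixed linearization at \emph{any} solution with a connection Laplacian (Section \ref{sec:lin}). For closedness we use the Hermitian-Einstein formulation and the Schwarz lemma of Garcia-Fern\'andez, Jordan and Streets \cite{GJS}. They control a solution away from $E$ in terms of the radius $R$ beyond which it is close to $\om_0$. The main step is to bound $R$, which we do by integral identities and comparison geometry (Section \ref{sec:R}). Near $E$ we bound a scalar potential by Ahlfors' length--area method (Section \ref{sec:E}). The resulting compactness gives uniqueness as well as existence.

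On compact K\"ahler manifolds, Streets \cite{St2} has recently proved the maximal existence conjecture for pluriclosed flow. That work also has to deal with the lack of a K\"ahler potential, and we claim no priority for the local estimate of Section \ref{sec:E}. We use no result from it.

\smallskip
Two questions remain open. We do not know whether the hypothesis near $E$ can always be dropped; it can if $X$ is a threefold and $E$ is a disjoint union of $(-1,-1)$-curves (Remark \ref{nodes}). Moreover, our results do not cover ends that are not conical, such as that of the metrics $g_{\pm1}$ of \cite{PR}.

\smallskip
\noindent{\bf Notation.} We write $\om=g(J\cdot,\cdot)$, $d^c=i(\db-\partial)$, $\om^{[k]}=\om^k/k!$, $dV=\om_0^{[n]}$, $B_\rho=\{r\leq\rho\}$ and $D^\perp a=da-Da$. The trace $\Lambda$ and the norm $|\cdot|$ refer to $g$, with $\Lambda\om=|\om|^2=n$. A subscript $0$ refers to $g_0$, as do the weighted H\"older spaces $C^{k,\alpha}_\lambda$.

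\section{Preliminaries}
We have $H^1(\Sigma,\R)=H^1(X,\R)=0$, because $\Sigma$ has positive Ricci curvature and $X$ is Ricci-flat with Euclidean volume growth. In particular, a closed $1$-form on an annulus $\{\rho\le r\le2\rho\}$, $\rho\gg1$, is exact.

\subsection{The equations}
Given a Hermitian metric $\om$, define $f$ by $\om^n=e^{2f}\om_0^n$ and set
\[
H=-d^c\om,\qquad \Theta=e^{-f}\om^{[n-2]},\qquad\Psi=e^{-f}\om^{[n-1]},\qquad\mu=e^{-f}\om^{[n]}=e^fdV.
\]
Let $\n^\pm=\n\pm\frac12g^{-1}H$, where $\n$ is the Levi-Civita connection; $\n^+$ is the Bismut connection. Let $d_f^*$ be the adjoint of $d$ with respect to $\mu$, and $\Delta_f=-d_f^*d$ on functions.

\begin{lemma}\label{eqs}
An AC pluriclosed metric is BHE if and only if $d\Psi=0$. In that case $\Delta_fu=\Lambda dd^cu$ and $d_f^*d^cu=0$ for every function $u$, and
\begin{gather}
d\om=\psi+\tfrac1{n-1}df\W\om\ \text{ with $\psi$ primitive},\qquad|H|^2=|\psi|^2+\tfrac1{n-1}|df|^2,\label{lee}\\
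(\Ric+\n^2f)(v,v)=\tfrac12|\iota_vH|^2,\label{ric}\\
d\Theta\W\sigma=\langle H,\sigma\rangle\mu\quad\text{for every $3$-form }\sigma,\label{cal}\\
d(H\W\Theta)=|H|^2\mu,\qquad\Delta_ff=-|H|^2,\qquad f\geq0.\label{dil}
\end{gather}
\end{lemma}
\begin{proof}
Let $\theta$ be the Lee form, so that $d\Psi=(\theta-df)\W\Psi$. The Chern Ricci form is $-dd^cf$, hence $\rho^B=dJ(\theta-df)$ by \cite{IP}. So $d\Psi=0$ implies $\rho^B=0$. Conversely, if $\rho^B=0$ then $\theta-df=d^cp$ for a function $p$ tending to $0$ at infinity. Differentiating $d\Psi=d^cp\W\Psi$ gives $\Lambda dd^cp=0$, and $p=0$ by the maximum principle.

Assume $d\Psi=0$. The claims about $u$ follow from $du\W d^cu'\W\Psi=\langle du,du'\rangle\mu$ and Stokes' theorem, and \eqref{lee} says that $\theta=df$. Equation \eqref{ric} is the soliton equation of a BHE metric with $\theta=df$, see \cite[Prop.~8.10]{GS}. By \eqref{lee},
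\[
e^fd\Theta=\psi\W\om^{[n-3]}-\tfrac1{n-1}df\W\om^{[n-2]},
\]
and Weil's formula shows that the Hodge dual of this form is $H$. This is \eqref{cal}, the calibration identity of \cite{GMW}. Hence $d(H\W\Theta)=d\Theta\W H=|H|^2\mu$. Since $H\W\Theta=-d^cf\W\Psi$, we get $\Delta_ff=-|H|^2$. Finally $f\ge0$, because $f$ is superharmonic and decays.
\end{proof}

\subsection{The Hermitian-Einstein equation}
We recall the construction of \cite{Bi,GJS}. If $dH=0$, the curvatures of $\n^\pm$ satisfy $R^-(v_1,v_2,v_3,v_4)=R^+(v_3,v_4,v_1,v_2)$. So $R^-$ has type $(1,1)$, and $\Lambda R^-=0$ when $\rho^B=0$. Use $g$ to identify $TX\otimes\C$ with $T^{1,0}\oplus\Lambda^{1,0}$. From $\n^-_vw=\n^+_wv+[v,w]$ one finds
\[
\n^-_{\bar Z}(Y,\xi)=\big(\db_{\bar Z}Y,\ \db_{\bar Z}\xi-H^{2,1}(\bar Z,Y,\cdot)\big),\qquad Z\in T^{1,0}.
\]
Thus $\n^-$ is the Chern connection of a holomorphic bundle $\cQ_H$ with the metric $g\oplus g^{-1}$.

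Let $\ho$ be pluriclosed and let $\om=\ho+Da$ be BHE. With $\beta=-i(da)^{2,0}$ we have $H^{2,1}=\hat H^{2,1}+\db\beta$. Hence $(Y,\xi)\mapsto(Y,\xi+\iota_Y\beta)$ is a holomorphic isomorphism $\cQ_{\hat H}\to\cQ_H$. So $\cQ_{\hat H}$ carries the two metrics
\[
\hat G=\hat g\oplus\hat g^{-1},\qquad G(Y,\xi)=|Y|_g^2+|\xi+\iota_Y\beta|_g^2,
\]
and the curvature of $G$ has zero $\om$-trace. Let $h=\hat G^{-1}G$. Then $\det h=1$, and $h$ and $da$ are smooth pointwise functions of each other. A bound on $\tr h$ is equivalent to a two-sided bound of $\om$ by $\ho$ together with a bound on $\beta$. Moreover,
\begin{equation}\label{HE}
\Lambda\big(\db(h^{-1}\hat\partial h)+\hat R^-\big)=0.
\end{equation}
The Bochner formula for the identity map $(\cQ_{\hat H},\hat G)\to(\cQ_{\hat H},G)$ gives the Schwarz inequality
\begin{equation}\label{schwarz}
\Delta_f\log\tr h\geq-C(n)\,|\Lambda\hat R^-|_{\hat G}.
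\end{equation}

The next lemma is an elliptic version of the higher order estimates of \cite{St1,JS,GJS}.

\begin{lemma}\label{reg}
If $\tr h\leq K$ on a ball, then all derivatives of $h$ are bounded on a smaller ball, in terms of $K$ and of bounds for $J$ and $\ho$.
\end{lemma}
\begin{proof}
By Schauder theory applied to \eqref{HE}, it suffices to bound $\hat\n h$. Suppose there is no such bound, and rescale at points where the product of $|\hat\n h|$ and the distance to the boundary is maximal. By $W^{2,p}$ and Schauder estimates, we obtain in the limit a bounded positive Hermitian matrix function $h$ on $\C^n$ with $\det h=1$, $|dh|(0)=1$ and
\[
g^{j\bar k}\partial_j\partial_{\bar k}h=g^{j\bar k}\,\partial_{\bar k}h\,h^{-1}\partial_jh\geq0,
\]
where $g^{j\bar k}$ is uniformly elliptic. For a constant vector $v$, the function $h(v,v)$ is a bounded subsolution. By the Krylov--Safonov weak Harnack inequality, the proportion of $\{|z|<\rho\}$ on which it lies below its supremum by more than a given $\varepsilon>0$ tends to $0$ as $\rho\to\infty$. Applying this to a countable dense set of vectors, we find points $z_l$ with $h(z_l)\to h_\infty$, where $h\leq h_\infty$ everywhere. As $\det h=\det h_\infty$, the function $h$ is constant, a contradiction.
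\end{proof}

\subsection{Two barrier functions}
Let $\ho$ be an AC pluriclosed metric, and let $\hat R_t^-$ be the curvature associated with $\ho_t=(1-t)\om_0+t\ho$, $t\in[0,1]$.

\begin{lemma}\label{psh}
There is a strictly plurisubharmonic function $\varphi:X\to[-\infty,\infty)$, smooth outside $E$ and equal to $-\infty$ on $E$, such that $\varphi=\log r+r^{-\varepsilon}$ for large $r$, with $\varepsilon>0$, and
\[
|\hat R_t^-(v,Jv)|_0\leq C\,dd^c\varphi(v,Jv)\qquad\text{for all }v\in T(X\setminus E),\ t\in[0,1].
\]
\end{lemma}
\begin{proof}
Choose $\varepsilon>0$ such that $\ho-\om_0$, $g_0-g_\cC$ and $J-J_\cC$ lie in $C^\infty_{-2\varepsilon}$. Let $v'$ be the component of $v$ orthogonal to $\partial_r$ and $J_\cC\partial_r$. The curvature of the cone annihilates these two vectors, so for large $r$
\[
|\hat R_t^-(v,Jv)|_0\leq Cr^{-2}\big(|v'|_0^2+r^{-2\varepsilon}|v|_0^2\big).
\]
On the other hand, $\varphi_\infty=\log r+r^{-\varepsilon}$ satisfies, for large $r$,
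\[
dd^c\varphi_\infty(v,Jv)\geq C^{-1}r^{-2}\big(|v'|_0^2+r^{-\varepsilon}|v|_0^2\big).
\]
Composing with a convex function, we get a smooth plurisubharmonic $\varphi_1$ on $X$ which equals $\varphi_\infty$ and is strictly plurisubharmonic outside a compact set $K\supset E$. So $X$ is $1$-convex. By \cite{CM}, it then carries a strictly plurisubharmonic function $\varphi_2$ which is $-\infty$ on $E$ and smooth elsewhere. Take $\varphi=\varphi_1+\varepsilon'\chi\varphi_2$, where $\chi$ is a compactly supported cut-off equal to $1$ near $K$ and $\varepsilon'>0$ is small.
\end{proof}

The second barrier comes from the Bakry--\'Emery comparison; the bound on the distance follows \cite{WY}.

\begin{lemma}\label{comp}
Let $\om\in\cM$. Suppose that the mean curvature of $\partial B_\rho$, minus the outer normal derivative of $f$, is at least $1/\rho$. Let $\mathsf d$ be the $g$-distance from $\partial B_\rho$ in $B_\rho$, and put $N=2n-1$. Then $\Delta_f\mathsf d\leq-1/\rho$ in the barrier sense, $\mathsf d\leq N\rho\,e^{2\sup f/N}$, and for every smooth $u\geq0$
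\begin{equation}\label{poinc}
\int_{B_\rho}u\,\mu\leq\rho\int_{B_\rho}|du|\,\mu+\rho\int_{\partial B_\rho}u\,e^{-f}d\mathrm{Area}_g.
\end{equation}
\end{lemma}
\begin{proof}
Along an inward normal geodesic, up to its cut point, let $j$ be the Jacobian of the normal exponential map with respect to $\mu$, and let $q=j'/j=\Delta_f\mathsf d$. By \eqref{ric}, $q'\leq-(q+f')^2/N$. Hence $q\leq-1/\rho$. So $\int uj\leq-\rho\int uj'\leq\rho\,u(0)j(0)+\rho\int|u'|j$, and integration over $\partial B_\rho$ gives \eqref{poinc}. The function $y=-e^{2f/N}q$ satisfies $y(0)\geq1/\rho$ and $y'\geq e^{-2f/N}y^2/N$. This bounds the length of the geodesic.
\end{proof}

\section{Computation of the linearized operator}\label{sec:lin}
Fix $\om\in\cM$. Let $P^\pm=(\n^\pm)^*\n^\pm$ on $1$-forms, the adjoint being taken with respect to $\mu$.

\begin{lemma}\label{weitz}
For every compactly supported real $1$-form $a$,
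\begin{align}
\int|\n^-a|^2\mu&=\int\big(2|Da|^2-(\Lambda da)^2+(d_f^*a)^2\big)\mu,\label{minus}\\
\int|\n^+a|^2\mu&=\int\big(2|D^\perp a|^2+(\Lambda da)^2+(d_f^*a)^2\big)\mu.\label{plus}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{ric}, $|\n^\pm a|^2=|\n a|^2+(\Ric+\n^2f)(a^\sharp,a^\sharp)\mp\langle a\W da,H\rangle$. By the weighted Bochner formula, the first two terms integrate to $\int(|da|^2+(d_f^*a)^2)\mu$. By \eqref{cal},
\[
-\int\langle a\W da,H\rangle\mu=\int da\W da\W\Theta=\int\big((\Lambda da)^2-|Da|^2+|D^\perp a|^2\big)\mu.\qedhere
\]
\end{proof}

The derivative of $\Psi$ in the direction of a $(1,1)$-form $\eta$ is
\begin{equation}\label{dot}
\dot\Psi(\eta)=\eta\W\Theta-\tfrac12(\Lambda\eta)\Psi.
\end{equation}
For a compactly supported $1$-form $c$, this and the polarization of \eqref{minus} give
\[
\int c\W d\dot\Psi(Da)=\int\big(\tfrac12\Lambda da\,\Lambda dc-\langle Da,Dc\rangle\big)\mu=-\frac12\int\langle La,c\rangle\mu,
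\]
where
\[
L=P^--dd_f^*.
\]
Thus $L$ is the linearization of $a\mapsto d\Psi(\om+Da)$, once closed $(2n-1)$-forms are identified with $d_f^*$-closed $1$-forms. In particular, $Ld=0$ and $d_f^*L=0$. The operator $L$ represents the Hessian of the dilaton functional of \cite{GRST}. For a related stability result in the compact case, see \cite{Lee}.

\begin{proposition}\label{lin}
\begin{enumerate}[i)]
\item Let $2-2n<\lambda<1$, and assume $\lambda-1$ admissible if $\lambda\geq0$. Then $P^-:C^{k+2,\alpha}_\lambda\to C^{k,\alpha}_{\lambda-2}$ is onto, and its kernel consists of exact forms.
\item For $\delta$ admissible and $k\geq3$, the operator $L$ induces an isomorphism
\[
C^{k+2,\alpha}_{\delta+1}/\{\text{closed forms}\}\longrightarrow\{b\in C^{k,\alpha}_{\delta-1}:d_f^*b=0\}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We use the Fredholm theory and the index change formula of \cite{LM}, see also \cite{CH1}. The operator $P^-$ is asymptotic to the connection Laplacian of the cone. In a radially parallel frame this is $-\partial_r^2-(2n-1)r^{-1}\partial_r+r^{-2}A$, with $A$ a non-negative self-adjoint operator on $\Sigma$. So the indicial roots are real, avoid $(2-2n,0)$, and carry no logarithmic terms. By \cite[Lemma 7.27]{CT}, see also \cite[Lemma 2.17]{HS}, a homogeneous harmonic $1$-form on $\cC$ of order in $[0,1)$ is the differential of a homogeneous harmonic function. In particular, $\lambda$ is not an indicial root.

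If $P^-a=0$ then $\Delta_f|a|^2\geq0$. Hence $P^-$ is injective at negative weights and, by duality, onto at non-indicial weights greater than $2-2n$. The same holds for $\Delta_f$. This proves i) for $\lambda<0$. For $\lambda\geq0$, the index formula shows that $\dim\ker P^-$ is the number $l$ of independent homogeneous harmonic functions on $\cC$ with degree in $[1,\lambda+1)$. By Lichnerowicz' bound no degree lies in $(0,1)$, so the kernel of $\Delta_f$ at weight $\lambda+1$ has dimension $l+1$. For $p$ in this kernel, $P^-dp=Ldp+dd_f^*dp=0$. These forms therefore exhaust $\ker P^-$.

For ii), let $d_f^*b=0$ and solve $P^-a=b$. Then $\Delta_f(d_f^*a)=-d_f^*P^-a=0$ and $d_f^*a$ decays. So $d_f^*a=0$ and $La=b$. Conversely, let $La=0$, and choose $p\in C^{k+3,\alpha}_{\delta+2}$ with $d_f^*(a+dp)=0$. Then $P^-(a+dp)=0$, and $a$ is closed by i).
\end{proof}

\section{Existence and uniqueness of the solutions}
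Let $\ho$ be as in Theorem \ref{main}, i). Fix admissible numbers $\delta<\delta'$ with $\gamma\coloneqq\ho-\om_0\in C^\infty_\delta$. By a \emph{solution} we mean a pair $(t,a)\in[0,1]\times C^{5,\alpha}_{\delta'+1}$ such that
\[
\om=\ho_t+Da>0,\qquad d\Psi=0.
\]
We write $\eta=\om-\om_0=t\gamma+Da$, and we define $h$ with respect to $\ho_t$. The proof of the identities in Lemma \ref{eqs} applies to solutions, and so does that of Lemma \ref{comp}. By \eqref{HE} and elliptic regularity, $da$ is smooth. Adding an exact form so that $d_0^*a=0$, we may assume that $a$ is smooth.

In this section all constants are independent of the solution. Our aim is the following estimate.

\begin{proposition}\label{apriori}
Every solution satisfies $\om\geq C^{-1}\om_0$ and $|\n_0^kda|_0\leq C_kr^{\delta-k}$ on $X$, for all $k$. If $t=0$, then $da=0$.
\end{proposition}

\subsection{Estimates on the end}
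Fix a large $R_0$, such that in particular $|\gamma|_0\leq\frac14$ and $\varphi=\log r+r^{-\varepsilon}$ for $r\geq R_0/4$. Given a solution, let $R$ be the least number $\geq R_0$ such that
\begin{equation}\label{defR}
|da|_0\leq\tfrac14(r/R)^{\delta'/2}\qquad\text{on }\{r\geq R\}.
\end{equation}
It exists because $da=O(r^{\delta'})$. For the same reason, if $R>R_0$ then equality holds in \eqref{defR} at some point.

On $\{r\geq R\}$ we have $\tr h\leq C$. By \eqref{schwarz} and Lemma \ref{psh}, the function $\log\tr h+A\varphi$ is $\Delta_f$-subharmonic on $X\setminus E$ for a large constant $A$, and it tends to $-\infty$ at $E$. Hence
\begin{equation}\label{inner}
\log\tr h\leq C+A\big(\max_{\partial B_R}\varphi-\varphi\big)\qquad\text{on }B_R\setminus E.
\end{equation}
In particular $\tr h\leq C$ on $\{r\geq R/4\}$. Applying Lemma \ref{reg} after rescaling, we get
\begin{equation}\label{ext}
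C^{-1}\om_0\leq\om\leq C\om_0,\qquad|\n_0^kda|_0\leq C_kr^{-k}\qquad\text{on }\{r\geq R/2\}.
\end{equation}

\begin{lemma}\label{decay}
Put $m(r)=r^\delta+(r/R)^{2-2n}$. Then $|\n_0^kda|_0\leq C_kr^{-k}m(r)$ on $\{r\geq R\}$. On $\{r\geq2R\}$ we have $da=dc$ for a $1$-form $c$ with $|c|_0\leq Cr\,m(r)$. If $t=0$, the term $r^\delta$ can be omitted.
\end{lemma}
\begin{proof}
For $\nu>0$, consider the statement
\[
(\mathrm S_\nu)\qquad|\n_0^kda|_0\leq C_kr^{-k}\big(r^\delta+(r/R)^{-\nu}\big)\quad\text{on }\{r\geq R\},\text{ for all }k.
\]
Interpolation between \eqref{defR} and \eqref{ext} gives $(\mathrm S_\nu)$ for $\nu=|\delta'|/4$. We show that $(\mathrm S_\nu)$ implies $(\mathrm S_{\nu'})$ whenever $\nu<\nu'\leq\min(2\nu,2n-2)$ and $\lambda=1-\nu'$ is allowed in Proposition \ref{lin}, i).

By \eqref{ext} and $H^1(\Sigma,\R)=0$, we can subtract from $a$ the differential of a compactly supported function so that $|\n_0^ka|_0\leq C_kR^{1-k}$ on $\{R\leq r\leq2R\}$. Let $\chi$ be a cut-off at scale $R$, equal to $0$ on $B_R$ and to $1$ outside $B_{2R}$. Expanding at $\om_0$, the equation reads
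\[
d\dot\Psi_0(Da)=-t\,d\dot\Psi_0(\gamma)-d(\mathsf q(\eta)),
\]
where $\mathsf q$ is a smooth pointwise function vanishing to second order at $\eta=0$. Hence $S=L_0(\chi a)$ is supported in $\{r\geq R\}$ and satisfies
\[
|\n_0^kS|_0\leq C_kr^{-1-k}\big(r^\delta+(r/R)^{-\nu'}\big).
\]
Using a cut-off at the radius where the two terms are equal, write $S=S_1+S_2$, with $S_1$ bounded by the first term and $S_2$ by the second. Proposition \ref{lin}, i), for $\om_0$ gives solutions of $P_0^-c_j=S_j$ with
\[
|\n_0^kc_1|_0\leq C_kr^{\delta+1-k},\qquad|\n_0^kc_2|_0\leq C_kR^{\nu'}r^{1-\nu'-k}.
\]
Let $c=c_1+c_2$. Since $S$ is coclosed, $d_0^*c$ is harmonic and decays, so it vanishes. Thus $L_0(\chi a-c)=0$. By Proposition \ref{lin}, ii), at an admissible weight close to $0$, the form $\chi a-c$ is closed. So $da=dc$ for $r\geq2R$, which proves $(\mathrm S_{\nu'})$.

After finitely many steps we reach $\nu'=2n-2$. If $t=0$, the same argument works without the term $r^\delta$.
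\end{proof}

\subsection{The bound on $R$}\label{sec:R}
\begin{lemma}\label{Rbound}
We have $R\leq C$. If $t=0$, then $da=0$.
\end{lemma}
\begin{proof}
Suppose that $R\to\infty$ along a sequence of solutions. At a point $x$ where equality holds in \eqref{defR}, Lemma \ref{decay} gives $(r/R)^{\delta'/2}\leq C(r/R)^\delta$. Hence $r(x)\leq T_1R$ for a constant $T_1$. By \eqref{ext},
\begin{equation}\label{lower}
\int_{\{R/2\leq r\leq2T_1R\}}|da|_0^2\,dV\geq C^{-1}R^{2n}.
\end{equation}
We show that this integral is in fact $o(R^{2n})$.

Put $\rho=TR$ with $T\geq T_0$. Here $T_0\geq2$ is chosen, using Lemma \ref{decay}, so that Lemma \ref{comp} applies to $B_\rho$. The constants $C$ do not depend on $T$, and $o(\cdot)$ refers to $R\to\infty$ with $T$ fixed. Thus $m(\rho)=o(1)+T^{2-2n}$. We repeatedly use the following consequence of monotonicity in $T$.
\begin{itemize}
\item[$(*)$] If a non-negative density has integral over $B_{TR}$ at most $R^k(o(1)+CT^{-2})$ for every $T\geq T_0$, then this integral is $o(R^k)$ for every $T$.
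\end{itemize}

\smallskip\noindent\emph{Step 1: the torsion.} The form $H\W\Theta_0$ is closed, so \eqref{dil} gives
\[
\int_{B_\rho}|H|^2\mu=\int_{\partial B_\rho}H\W(\Theta-\Theta_0)\leq C\rho^{2n-2}m(\rho)^2.
\]
By $(*)$ this integral is $o(R^{2n-2})$, and by \eqref{lee} so is $\int_{B_\rho}|df|^2\mu$. In view of \eqref{ext}, $R|df|\to0$ uniformly on $\{R\leq r\leq TR\}$ for every $T$. Since $f\leq Cm(r)$ for $r\geq R$, it follows that $\sup_{r\geq R}f\to0$.

\smallskip\noindent\emph{Step 2: the volume.} Taking $u=1$ in \eqref{poinc}, we get $\mu(B_\rho)\leq C\rho^{2n}$. Taking $u=f$, and using the Cauchy--Schwarz inequality and Step 1, we get
\begin{equation}\label{vol}
\int_{B_\rho}(e^f-1)\,dV=\int_{B_\rho}(1-e^{-f})\,\mu\leq\int_{B_\rho}f\mu=o(R^{2n}).
\end{equation}

\smallskip\noindent\emph{Step 3: the metric.} Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\om$ with respect to $\om_0$, and put $\mathsf e=\sum\lambda_j-n$. As $\prod\lambda_j=e^{2f}\geq1$, the arithmetic--geometric mean inequality gives $\mathsf e\geq0$ and $e^f\sum\lambda_j^{-1}\geq ne^{f-2f/n}\geq n$. Therefore
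\begin{equation}\label{point}
\eta\W(\Psi_0-\Psi)=\Big(\mathsf e+e^f\sum\lambda_j^{-1}-ne^f\Big)dV\geq\big(\mathsf e-n(e^f-1)\big)dV.
\end{equation}
We estimate the integral of the left-hand side, using $\eta=t\gamma+Da$. The forms $\Psi,\Psi_0$ are closed, and $a-c$ is exact on $\partial B_\rho$. Hence
\[
\int_{B_\rho}Da\W(\Psi_0-\Psi)=\int_{\partial B_\rho}c\W(\Psi_0-\Psi)\leq C\rho^{2n}m(\rho)^2=R^{2n}\big(o(1)+CT^{4-2n}\big).
\]
Next, since $\delta+2>0$, the function $\tilde\varphi=r^{\delta+2}+A'\varphi$ satisfies $r^\delta\om_0\leq Cdd^c\tilde\varphi$ as currents on $X$, for $A'$ large. As $\Psi+\Psi_0$ is closed and positive,
\[
\Big|\int_{B_\rho}\gamma\W(\Psi_0-\Psi)\Big|\leq C\int_{\partial B_\rho}d^c\tilde\varphi\W(\Psi_0+\Psi)\leq C\rho^{2n+\delta}=o(R^{2n}).
\]
Because $n\geq3$, these estimates together with \eqref{vol}, \eqref{point} and $(*)$ give
\begin{equation}\label{trace}
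\int_{B_\rho}\mathsf e\,dV=o(R^{2n}).
\end{equation}
On $\{r\geq R/2\}$ we have $\mathsf e\geq\sum(\lambda_j-1-\log\lambda_j)\geq C^{-1}|\eta|_0^2$ by \eqref{ext}. So the integrals of $|\eta|_0^2$ and $|Da|_0^2$ over the annulus in \eqref{lower} are $o(R^{2n})$.

\smallskip\noindent\emph{Step 4: the form $D^\perp a$.} Since $\sum_{j<k}\lambda_j\lambda_k\geq\binom n2$,
\[
\eta\W\eta\W\Theta_0=2\sum_{j<k}(\lambda_j-1)(\lambda_k-1)\,dV\geq-2(n-1)\,\mathsf e\,dV.
\]
Also $|\eta|_0\leq\mathsf e+2n$, so $Da\W Da\W\Theta_0\geq-C(\mathsf e+r^\delta)dV$. Now integrate the identity
\[
da\W da\W\Theta_0=|D^\perp a|_0^2\,dV+Da\W Da\W\Theta_0.
\]
The result is
\[
\int_{B_\rho}|D^\perp a|_0^2\,dV\leq\int_{\partial B_\rho}c\W dc\W\Theta_0+C\int_{B_\rho}(\mathsf e+r^\delta)\,dV\leq R^{2n}\big(o(1)+CT^{4-2n}\big).
\]
By $(*)$ this is $o(R^{2n})$. Together with Step 3, this contradicts \eqref{lower}.

\smallskip
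Finally, consider a single solution with $t=0$. All the terms involving $\gamma$ or $r^\delta$ are then absent, and the boundary integrals above tend to $0$ as $\rho\to\infty$. Step 1 gives $H=0$, hence $f=0$. Step 3 gives $\mathsf e=0$, hence $Da=0$. Step 4 gives $D^\perp a=0$.
\end{proof}

By \eqref{inner} and Lemmas \ref{reg}, \ref{decay} and \ref{Rbound}, the estimates of Proposition \ref{apriori} hold outside any fixed neighbourhood of $E$. If $X$ is Stein, the proposition is proved.

\subsection{Estimates near the exceptional set}\label{sec:E}
It remains to prove the following.

\begin{lemma}\label{near}
Let $U$ be a relatively compact open neighbourhood of $E$ such that $d\ho=0$ near $\overline U$. Then $\tr h\leq C$ on $U$.
\end{lemma}
\begin{proof}
By Lemmas \ref{decay} and \ref{Rbound}, we can fix $\rho$ so large that, for all solutions, $\overline U$ lies in the interior of $B_\rho$, $\Delta_fr^{-1}\leq0$ for $r\geq\rho$, and Lemma \ref{comp} applies to $B_{6\rho}$. We write a decaying solution of a Poisson equation for $\Delta_f$ without further comment; it exists in $C^\infty_{-1}$ when the source has compact support.

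\smallskip\noindent\emph{Step 1: $f$ and $|D^\perp a|$ are bounded.} This is a version of the torsion potential estimate of \cite{St1}. On $U$ we have $\hat H=0$, so $\cQ_{\hat H}=T^{1,0}\oplus\Lambda^{1,0}$ holomorphically. The projection $\pi$ onto $T^{1,0}$ and the $n$-vector $\Omega^{-1}$ are holomorphic sections of $\operatorname{End}\cQ_{\hat H}$ and $\Lambda^n\cQ_{\hat H}$. Their squared $G$-norms are $\Delta_f$-subharmonic, because the curvature of $G$ has zero trace, and they are bounded on $\partial U$. Since $|\beta|\leq C|\pi|_G$ and $e^f\leq C|\Omega^{-1}|_G$, we get $f+|D^\perp a|\leq C$ on $U$, hence on $X$.

\smallskip\noindent\emph{Step 2: a bounded barrier.} Let $0\leq\zeta\leq1$ be a cut-off equal to $1$ on $B_{2\rho}$ and supported in $B_{3\rho}$. Let $w\geq0$ be the decaying solution of $\Delta_fw=-\zeta$. Comparison with $r^{-1}$ gives $w\leq\frac12\sup w$ on $\partial B_{6\rho}$. Lemma \ref{comp} then gives $w\leq\frac12\sup w+6\rho\,\mathsf d$ on $B_{6\rho}$, and $\mathsf d\leq C$ by Step 1. The supremum is attained in $B_{3\rho}$, so $w\leq C$.

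\smallskip\noindent\emph{Step 3: a decomposition of $a$.} After adding an exact form, $a$ is uniformly bounded with all derivatives on $\{\rho\leq r\leq2\rho\}$. Let $a_1=\chi a$, where $\chi=1$ on $B_\rho$ and $\chi=0$ outside $B_{2\rho}$. Let $u,p$ be the decaying solutions of $\Delta_fu=\Lambda da_1$ and $\Delta_fp=-d_f^*a_1$. The function $u$ plays the role of the potential in \cite{TWY}. The decaying form $b=a_1-d^cu-dp$ satisfies
\[
\Lambda db=0,\qquad d_f^*b=0,\qquad D^\perp b=D^\perp a_1,
\]
and
\begin{equation}\label{split}
\om=\ho_t+dd^cu+Db\qquad\text{on }B_\rho.
\end{equation}
Polarizing \eqref{plus}, we get $P^+b=2d_f^*\sigma$ with $\sigma=D^\perp a_1$. On $U$ we have $d\sigma=-d\om$. Moreover $e^{-f}{*}\sigma=\sigma\W\Theta$, since $\sigma$ has type $(2,0)+(0,2)$. So \eqref{cal} gives $|d_f^*\sigma|\leq C|H|(1+|\sigma|)$ on $U$. By Step 1, $|P^+b|\leq C(\zeta+|H|^2)$ on $X$. By Kato's inequality and \eqref{dil}, the decaying function $|b|-C(w+f)$ is subharmonic. Hence
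\begin{equation}\label{bbound}
|b|\leq C.
\end{equation}

\smallskip\noindent\emph{Step 4: reduction to a bound on $u$.} On $B_\rho$ we have $\Delta_fu=n-\Lambda\ho_t$. Thus $-A\Delta_f\varphi\leq\Delta_fu\leq C\zeta$ on $X\setminus E$ for $A$ large. The second inequality gives $u\geq-Cw\geq-C$.

Put $M'=\max(0,\max_{\partial B_{2\rho}}u)$. Comparison with $r^{-1}$ gives $u\leq M'/2$ on $\partial B_{4\rho}$. The first inequality then gives $u+A\varphi\leq M'/2+C$ on $B_{4\rho}$. Evaluating on $\partial B_{2\rho}$ shows that $M'\leq C$. As $\varphi$ is locally integrable,
\begin{equation}\label{L1}
\int_{B_\rho}|u|\,dV\leq C.
\end{equation}
On $U$, inequality \eqref{schwarz} gives $\Delta_f\log\tr h\geq-A\Lambda\ho_t$, after increasing $A$. So $\log\tr h-Au-Anw$ is subharmonic on $U$, and it is bounded above on $\partial U$. With $M=\max(1,\max_{\overline U}u)$, we obtain
\begin{equation}\label{exp}
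\tr h\leq Ce^{AM},\qquad\om\leq Ce^{AM}\om_0\qquad\text{on }B_\rho.
\end{equation}

\smallskip\noindent\emph{Step 5: the length--area argument.} Let $x\in\overline U$ be a maximum point of $u|_{\overline U}$. Take a holomorphic chart $\{|z|<2\}\subset B_\rho$ centred at $x$, in which $\om_0$ is uniformly equivalent to the Euclidean metric. Fix a complex line through $0$, and let $\mathbb D_s$ be its disc of radius $s$. Let $\mathrm{Ar}(s)$ be the $g$-area of $\mathbb D_s$ and $\ell(s)$ the $g$-length of $\partial\mathbb D_s$. On a complex curve $Db=db$. So \eqref{split} and \eqref{bbound} give
\[
\int_{\mathbb D_s}dd^cu=\mathrm{Ar}(s)-\int_{\mathbb D_s}\ho_t-\int_{\partial\mathbb D_s}b\geq-Cs^2-C\ell(s).
\]
By Jensen's formula, for $s_0\in[\frac12,1]$,
\[
u(x)\leq\operatorname*{mean}_{\partial\mathbb D_{s_0}}u+C+C\int_0^1\ell(s)\frac{ds}s.
\]
We have $\ell(s)\leq Ce^{AM/2}s$ by \eqref{exp}, and $\ell(s)^2\leq2\pi s\,\mathrm{Ar}'(s)$ by the Cauchy--Schwarz inequality. Use the first bound for $s\leq e^{-AM/2}$, and the second one with Cauchy--Schwarz for $s\geq e^{-AM/2}$. This gives
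\[
\int_0^1\ell(s)\frac{ds}s\leq C+\big(\pi AM\,\mathrm{Ar}(1)\big)^{1/2}.
\]
Now average over $s_0$ and over all lines. The contribution of the mean of $u$ is bounded by \eqref{L1}. By Crofton's formula, the average of $\mathrm{Ar}(1)$ is a constant multiple of
\[
I=\int_{0<|z|<1}\om\W(dd^c\log|z|^2)^{n-1}.
\]
We bound $I$ by Skoda's argument. Let $l_\epsilon=\log(|z|^2+\epsilon)$, and let $\chi_1$ be a cut-off in the chart equal to $1$ for $|z|\leq1$. Since $dd^c\om=0$,
\[
\int dd^c(\chi_1l_\epsilon)\W(dd^cl_\epsilon)^{n-2}\W\om=0.
\]
On $\{|z|\geq1\}$ the integrand is bounded by $C\om\W\Psi_0$. So Fatou's lemma gives
\[
I\leq C\int_{B_\rho}\om\W\Psi_0=C\int_{B_\rho}\ho_t\W\Psi_0+C\int_{\partial B_\rho}a\W\Psi_0\leq C.
\]
Altogether $M\leq C+C\sqrt M$. Thus $M\leq C$, and \eqref{exp} proves the lemma.
\end{proof}

Together with Lemma \ref{reg}, this completes the proof of Proposition \ref{apriori}.

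\subsection{Proof of Theorem \ref{main}, i) and ii)}
Let $\cB$ be the Banach space $C^{5,\alpha}_{\delta'+1}/\{\text{closed forms}\}$. The map $(t,[a])\mapsto d\Psi(\ho_t+Da)$ is smooth on the open subset of $[0,1]\times\cB$ where $\ho_t+Da>0$. It takes values in the closed $(2n-1)$-forms of class $C^{3,\alpha}_{\delta'-1}$. Let $\mathcal S$ be its zero set.

By Proposition \ref{apriori}, every point of $\mathcal S$ defines an element of $\cM$. By Proposition \ref{lin} and the implicit function theorem, the projection $\mathcal S\to[0,1]$ is a local homeomorphism.

Proposition \ref{apriori} also bounds $L_0a$ in $C^{k,\alpha}_{\delta-1}$ for every $k$. By Proposition \ref{lin} for $\om_0$, at the weights $\delta$ and $\delta'$, each $[a]$ has a representative in $C^\infty_{\delta+1}$ that is uniformly bounded in $C^{6,\alpha}_{\delta+1}$. This space embeds compactly in $C^{5,\alpha}_{\delta'+1}$, and $\om\geq C^{-1}\om_0$. So $\mathcal S$ is compact.

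Therefore $\mathcal S\to[0,1]$ is a finite covering. Its fibre over $0$ is the single point $[0]$, so its fibre over $1$ is a single point too. The corresponding metric satisfies $\om-\om_0\in C^\infty_\delta$. Since $\delta'$ can be taken arbitrarily close to $0$, this metric is unique in the whole class of $\ho$. This proves i).

If $X$ is Stein, then $\varphi$ is smooth and $d^c\varphi\in C^\infty_{-1}$. For any pluriclosed $\gamma\in C^\infty_{<0}$, the form $\om_0+\gamma+A\,dd^c\varphi$ is positive for large $A$, and it represents the class $[\gamma]$. So ii) follows from i). \qed

\begin{remark}\label{nodes}\upshape
Let $n=3$ and let $E$ be a disjoint union of $(-1,-1)$-curves. Then the class of every AC pluriclosed metric $\ho$ contains a metric which is K\"ahler near $E$, so Theorem \ref{main}, i), applies to it.

Indeed, each curve has a neighbourhood $V$ isomorphic to a disc bundle in $\mathcal O(-1)^{\oplus2}$. There $H^1(V,\Omega^2)=H^1(V,\mathcal O)=H^2(V,\mathcal O)=0$, and every holomorphic $3$-form is the differential of a holomorphic $2$-form. So $\partial\ho=\db\beta_0$ for a $(2,0)$-form $\beta_0$ that can be chosen $\partial$-closed, hence equal to some $\partial\alpha_0$. The form $\ho+D(\alpha_0+\bar\alpha_0)$ is closed and has positive integral over the curve. It therefore differs from a positive multiple of $\om_0$ by $dd^c$ of a function on $V$.

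After cutting off, we get a representative of the class which is K\"ahler near $E$ and equals $\ho$ outside a compact set. Adding a large multiple of $dd^c$ of a regularized maximum of $\varphi$ and a very negative constant makes it positive everywhere.
\end{remark}

\section{The space of solutions on threefolds}
Let $X$ be as in Theorem \ref{three}. In this section all operators refer to $g_0$. Put $\cH_\delta=\cH\cap C^\infty_\delta$.

\begin{lemma}\label{hodge}
Every element of $\cH$ is a pluriclosed $(1,1)$-form, and the map $\cH\to\cA$ is an isomorphism. For admissible $\delta$, the space $\cH_\delta$ corresponds to the classes having a representative in $C^\infty_\delta$.
\end{lemma}
\begin{proof}
By Proposition \ref{lin}, every class has exactly one representative $\gamma$ with $d\dot\Psi_0(\gamma)=0$. It lies in $C^\infty_\delta$ as soon as some representative does. Applying $dd^c$ to \eqref{dot} shows that $\Lambda\gamma$ is harmonic, hence zero. Then $*\gamma=-\gamma\W\om_0$ is closed. So $d\gamma$ is primitive and $*d\gamma=-d^c\gamma$. As $dd^c\gamma=0$, the form $\gamma$ is harmonic.

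Conversely, let $\gamma\in\cH$. Then $\Lambda\gamma$, $\gamma^{2,0}$ and $d^*\gamma$ are harmonic and decay. They vanish by the Bochner formula, since $g_0$ is Ricci-flat K\"ahler. Hence $d\dot\Psi_0(\gamma)=0$ and $*d\gamma=-d^c\gamma$, and $d^*d\gamma=0$ gives $dd^c\gamma=0$.
\end{proof}

We need the following facts on the Hodge Laplacian on $2$-forms of a non-flat Calabi--Yau cone of dimension three; see \cite[Section 4 and Appendix A]{FHN}. Its indicial roots are real. The solutions of order $-2$, logarithms included, are the forms $\tau_0+\tau_1\log r$, where $\tau_0,\tau_1$ are harmonic $2$-forms on $\Sigma$. Such forms $\tau$ are primitive of type $(1,1)$ and satisfy $*_\Sigma\tau=\pm d^c\log r\W\tau$. If $\Sigma$ is regular, $-2$ is the only possible root in $(-4,0)$.

\begin{proof}[Proof of Theorem \ref{three}, i), ii) and iv)]
The bijection in i) follows from Theorem \ref{main} and Lemma \ref{hodge}, and $\dim\cH<\infty$ by Fredholm theory. Under this bijection, $\cH_\delta$ corresponds to the metrics with $\om-\om_0\in C^\infty_\delta$, for every admissible $\delta$.

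Take $\delta=-2+\varepsilon$ with $\varepsilon>0$ so small that $(-2,\delta]$ contains no indicial root. Then $\cH_\delta$ does not depend on $\varepsilon$. By duality, the indices of the Laplacian at the weights $-2\pm\varepsilon$ are opposite, and they differ by $2b_2(\Sigma)$. Hence $\dim\cH_\delta\geq b_2(\Sigma)$, which proves i).

Now let $b_2(X)=0$. The flux is a linear map $\cH_\delta\to H^3(\Sigma,\R)$, and we claim that it is injective. Every $\gamma\in\cH_\delta$ has an expansion
\[
\gamma=\tau_0+\tau_1\log r+O(r^{-2-\varepsilon'}),\qquad\varepsilon'>0,
\]
which can be differentiated, and its flux is $\pm[*_\Sigma\tau_1]$. If the flux vanishes, then $\tau_1=0$ and $d\gamma=O(r^{-3-\varepsilon'})$. Since $d^*d\gamma=0$, integration by parts gives $d\gamma=0$. So $\gamma$ is exact. As $\delta>-2$, radial integration on the end yields a primitive in $C^\infty_{\delta+1}$. Thus $[\gamma]=0$ in $\cA$, and $\gamma=0$ by Lemma \ref{hodge}.

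Since $b_3(\Sigma)=b_2(\Sigma)$, the flux map is an isomorphism. A metric with non-zero flux is not K\"ahler, and the one with zero flux is $\om_0$. If $\Sigma$ is regular, then $\cH=\cH_\delta$. This proves ii).

The quadric has $b_2=0$ and a regular link, so an element of $\cM$ is determined by its flux. The connected group $\SO(4)$ preserves $\cM$ and acts trivially on $H^3(\Sigma,\R)$. Hence it fixes every element of $\cM$. By \cite{PR}, an invariant BHE metric on $Q_3$ is homothetic to $g_c$ for some $|c|\leq1$, and the scalar curvature of $g_{\pm1}$ tends to $6$ at infinity. So $|c|<1$, which proves iv).
\end{proof}

\begin{remark}\upshape
The examples in the introduction are Milnor fibres of weighted homogeneous isolated singularities, so they have $b_2=0$. The cone $\{\sum z_j^3=0\}$ is Calabi--Yau, with regular link and $b_2(\Sigma)=6$. The cones $\{xy=z^p+w^p\}$ are Calabi--Yau by \cite{CS}, with $b_2(\Sigma)=p-1$. In each case the smoothing is a deformation of negative weight, so it is AC Calabi--Yau by \cite[Theorem A]{CH2}.
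\end{remark}

\section{Scalar curvature and Bismut holonomy}
\begin{proof}[Proof of Theorem \ref{main}, iii)]
The equation $d\Psi=0$ says that $\Omega/|\Omega|$ is $\n^+$-parallel, see \cite{GMW}. So the Bismut holonomy group is contained in $\SU(n)$. By the Ambrose--Singer theorem, there are $n^2-1$ paths in $\cC$ with a common starting point, and curvature endomorphisms at their endpoints, whose parallel translates to the starting point are linearly independent.

Pull back $(\rho^{-2}g,J)$ by the dilation of factor $\rho$. As $\rho\to\infty$, these structures converge smoothly to $(g_\cC,J_\cC)$ on compact subsets of the cone. Their Bismut connections therefore converge to the Levi-Civita connection of $g_\cC$. For large $\rho$, the corresponding translates of the Bismut curvature are still linearly independent. So the holonomy algebra has dimension $n^2-1$, and the group is $\SU(n)$.
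\end{proof}

\begin{proof}[Proof of Theorem \ref{three}, iii)]
A non-flat cone over a compact link has irreducible restricted holonomy, by Gallot's theorem. For a Ricci-flat K\"ahler threefold this forces the holonomy algebra to be $\mathfrak{su}(3)$, so Theorem \ref{main}, iii), applies.

The trace of \eqref{ric} is $\mathrm{Scal}_g+\Delta f=\frac32|H|^2$, and $\Delta f=|df|^2-|H|^2$ by \eqref{dil}. Using \eqref{lee} with $n=3$, we obtain
\[
\mathrm{Scal}_g=\tfrac52|H|^2-|df|^2=\tfrac52|\psi|^2+\tfrac14|df|^2.
\]
This is non-negative, and it vanishes exactly where $d\om=0$.
\end{proof}

\end{document}
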